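# Ball quotients and Shimura varieties are almost always of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in all sufficiently large dimensions, the quotient of the complex ball by any lattice is of general type. The lattice may have torsion and cusps, and need not be arithmetic. We also prove that each bounded symmetric domain has only finitely many irreducible congruence quotients that are not of general type. Hence, over all dimensions together, only finitely many congruence ball quotients are not of general type.

## 1. Introduction

Kondō [Ko] studies the moduli space of plane quartics with level 2 structure. It is both a rational variety and, birationally, a quotient of the 6-ball, and he recovers Coble's projective model of it from automorphic forms. Similar descriptions are known for points on a line, cubic surfaces, cubic threefolds and Enriques surfaces. Can this list go on indefinitely? These moduli spaces are unirational, so the question leads to the Kodaira dimension of locally symmetric varieties for groups with torsion.

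Let $\mathcal D$ be a bounded symmetric domain of dimension $n$. Let $G=\operatorname{Aut}\mathcal D$, and let $\Gamma\subset G$ be a lattice. Put $X=\mathcal D/\Gamma$, and let $Y$ be a smooth projective model of $X$. Then $X$ is of general type when
$$\operatorname{vol}(K_Y)=\limsup_m \ n!\,h^0(mK_Y)/m^n>0 .$$
We measure subsets of $X$ by $\omega^n$, where $\omega$ is the invariant Kähler form representing $c_1(K)$. The *$R$-thin part* consists of the points moved a distance at most $R$ by some $\gamma\ne1$. Let $\theta_R(\Gamma)\in[0,1]$ be its share of the volume of $X$.

**Theorem A.** There are absolute constants $C$ and $\rho<1$ such that, for every $n\ge2$ and every lattice $\Gamma\subset \mathrm{PU}(n,1)$,
$$\operatorname{vol}(K_Y)\ \ge\ \bigl(1-C\rho^{\,n}\theta_1(\Gamma)\bigr)\operatorname{vol}X .$$
In particular, there is an absolute constant $N$ such that every finite-volume ball quotient of dimension at least $N$ is of general type.

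Call $\Gamma$ irreducible, arithmetic or congruence if $\Gamma^\circ=\Gamma\cap G^\circ$ is so.

**Theorem B.** Fix any bounded symmetric domain $\mathcal D$. Consider, up to conjugacy, the irreducible arithmetic lattices $\Gamma\subset\operatorname{Aut}\mathcal D$ for which $\mathcal D/\Gamma$ is not of general type.

1. They lie in finitely many commensurability classes.
2. Only finitely many of them are congruence lattices.
3. If $\mathcal D$ is irreducible of rank at least 2, there are only finitely many of them.

**Corollary C.** Over all dimensions together, only finitely many conjugacy classes of congruence lattices, and finitely many commensurability classes of arithmetic lattices, give ball quotients that are not of general type.

So Kondō's example belongs to a finite list. Theorem A also shows that no unirational moduli space of dimension at least $N$ is birational to a ball quotient. In these dimensions no algebra of automorphic forms on the ball is free. These results are complex counterparts of the dimension bounds and finiteness theorems for real hyperbolic reflection groups.

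### Previous results

- Bakker and Tsimerman [BT] proved that ball quotients of dimension at least 4 are of general type when the lattice is torsion-free, also at infinity.
- With torsion, the best result for balls is that of Horinaga, Maeda and Yamauchi [HMY]. It concerns unitary groups of Hermitian lattices over imaginary quadratic fields of odd discriminant less than $-3$, with $n$ even. It gives finiteness for $n>12$ and general type for $n>207$. It does not cover odd dimensions, compact quotients, nonarithmetic lattices, or the Gaussian and Eisenstein groups of moduli theory.
- For other domains, Tai [Ta], Freitag and Mumford treated $\mathcal A_g$. Borisov [Bo] proved finiteness for subgroups of $\mathrm{Sp}_4(\mathbb Z)$. Following Gritsenko, Hulek and Sankaran [GHS], Ma [Ma] proved finiteness for orthogonal groups of lattices of signature $(2,n)$ with $n\ge21$ or $n=17$, and for stable orthogonal groups with $n\ge9$. Horinaga and Maeda [HM1, HM2] treat further unitary and tube-type families above suitable dimension bounds.

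Our constant $N$ is computable but very large. Where [HMY] applies, its bound is much better. Theorem B is ineffective, and we do not prove a dimension bound in higher rank.

### Method

We construct no special automorphic form and use no arithmetic volume formula. As in [Ta], we count the conditions for a pluricanonical form to extend to $Y$. For the ball, we bound their number by volumes of narrow tubes around fixed loci and cusps. Widening these tubes multiplies their volumes by an exponential factor, and discreteness forces the wider tubes to overlap much less than that.

For Theorem B we show that a small thin part implies general type. We then apply the Benjamini–Schramm convergence theorems of Frączyk, Hurtado and Raimbault [FHR] and of [ABB].

## 2. The canonical divisor

Assume that $\Gamma$ is arithmetic or that $\mathcal D$ is a ball. Choose a neat subgroup $\Gamma'\subset\Gamma^\circ$, normal of finite index in $\Gamma$. Put $Q=\Gamma/\Gamma'$ and $X'=\mathcal D/\Gamma'$.

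There is a smooth projective $Q$-equivariant toroidal compactification $\bar X'$ with normal crossing boundary $D$. The bundle $L=K_{\bar X'}+D$ is nef, and $L^n=\operatorname{vol}X'$. The invariant metric on $\Omega^1(\log D)$ is good in Mumford's sense. See [AMRT, Mu], and [Mo] for nonarithmetic lattices.

Take $Y$ to be a resolution of $\bar X'/Q$, and let $Y'$ be its normalization in $\mathbb C(X')$. We have a finite map $\pi:Y'\to Y$ and a birational morphism $\mu:Y'\to\bar X'$.

For a prime divisor $E\subset Y'$, let $e_E$ be the ramification index of $\pi$. Let $A_E-1$ be the order along $E$ of a local generator of $L$, viewed as a meromorphic $n$-form. Then $A_E\ge0$, and $A_E\ge1$ if $\mu(E)\not\subset D$. The ramification formula gives
$$\pi^*K_Y=\mu^*L-\sum_E(e_E-A_E)E. \tag{1}$$
Also $\operatorname{vol}(\pi^*K_Y)=|Q|\operatorname{vol}(K_Y)$ and $\operatorname{vol}X'=|Q|\operatorname{vol}X$.

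A *fixed space* is the fixed set $F\subset\mathcal D$ of an element $g\neq1$ of finite order in $\Gamma$. If $\gamma\in\Gamma'$ and $\gamma F$ meets $F$, then the commutator $[\gamma,g]\in\Gamma'$ has a fixed point, so it is trivial. Hence the stabilizer $\Gamma'_F$ centralizes $g$, and $Z=F/\Gamma'_F$ is a component of the fixed locus of $g$ on $X'$. There are finitely many such $Z$.

## 3. Elements close to the identity in U(n,1)

Sections 3–5 prove Theorem A. **All constants in these sections are independent of $n$ and $\Gamma$**, except those in error terms as $m\to\infty$.

Let $V$ be a Hermitian space of signature $(n,1)$. Represent points of the ball $\mathbb B$ by vectors with $\langle z,z\rangle=-1$. Normalize distance by $\cosh\operatorname{dist}(z,z')=|\langle z,z'\rangle|$. Each $z$ defines a positive definite norm
$$|v|_z^2=\langle v,v\rangle+2|\langle v,z\rangle|^2,$$
with operator norm $\|\cdot\|_z$. We have
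$$\|g\|_z=e^{\operatorname{dist}(z,gz)}\ \ (g\in \mathrm U(V)),\qquad \|\cdot\|_{z'}\le e^{2\operatorname{dist}(z,z')}\|\cdot\|_z .$$
Write $uv^*$ for the operator $x\mapsto\langle x,v\rangle u$. Its norm is $|u|_z|v|_z$.

Let $\tilde\Gamma\subset\mathrm U(V)$ be the preimage of $\Gamma$. An element $\gamma\in\tilde\Gamma$ is *$\epsilon$-small at $z$* if $\|\gamma-1\|_z\le\epsilon$. Its inverse is then $\epsilon$-small too.

Lift each element $g\in\Gamma$ of finite order so that it fixes a negative vector. Its other eigenvalues are $e^{2\pi ia_j}$, with *weights* $a_j\in[0,1)$. Its *age* is $\sum a_j$. Call $g\ne1$ *acute* if its age is less than 1 and all its weights are less than $1/2$. A *reflection* will mean an element with exactly one nonzero weight, equal to $1/2$.

We use the standard description of a cusp. In Siegel coordinates,
$$\mathbb B=\{(\zeta,\tau)\in\mathbb C^{n-1}\times\mathbb C:\operatorname{Im}\tau>|\zeta|^2\}.$$
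The stabilizer of the cusp acts on $\zeta$ as a crystallographic group. Its linear parts, called *rotations*, are unitary and preserve a lattice. Elements with trivial rotation are Heisenberg translations. Two of these, with translation vectors $b,b'$, commute exactly when $\operatorname{Im}\langle b,b'\rangle=0$.

The kernel of the action on $\zeta$ is generated by a vertical translation $T:\tau\mapsto\tau+t$. Its unipotent lift is $T=1\pm i\,vv^*$, for an isotropic vector $v$ that we call the *cusp vector*. We have
$$\|T-1\|_z=|v|_z^2=t/(\operatorname{Im}\tau-|\zeta|^2). \tag{2}$$

**Lemma 1.** There is an absolute integer $q$ such that every rotation $R$ of age less than 1 satisfies $R^q=1$.

*Proof.* Suppose an eigenvalue has order $l>2$. The real characteristic polynomial of $R$ is integral. So for each $j$ prime to $l$, at least one of $e^{\pm2\pi ij/l}$ is an eigenvalue. The age is therefore at least
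$$\sum_{j<l/2,\ (j,l)=1}j/l\ \ge\ \varphi(l)^2/(8l).$$
This tends to infinity with $l$. ∎

We use an observation going back to Frobenius.

**(F)** *Let $a,b$ be isometries of a nondegenerate Hermitian space, with $a$ diagonalizable and commuting with $bab^{-1}$. Suppose an eigenspace $V_\lambda$ of $a$ with $|\lambda|=1$ is not $b$-stable. Then there is $y$ with $\langle by,y\rangle=0$ and $by\ne y$.*

Indeed, $bV_\lambda$ is $a$-stable. So it contains an eigenvector $by$ of $a$ with eigenvalue different from $\lambda$.

**Lemma 2.** A subgroup $H\subset\tilde\Gamma$ generated by elements that are $\frac1{10}$-small at $z$ satisfies one of the following.

- (a) It is abelian and consists of diagonalizable operators.
- (b) It consists of scalar multiples of Heisenberg translations at one cusp.

*Proof.* We follow Zassenhaus. For $\frac1{10}$-small $a,b$,
$$\|[a,b]-1\|_z\le2\|a^{-1}\|_z\|b^{-1}\|_z\|a-1\|_z\|b-1\|_z\le\tfrac14\|b-1\|_z. \tag{3}$$
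Commutators lie in the discrete group $\tilde\Gamma\cap\mathrm{SU}(V)$. So all long iterated commutators of the generators are trivial, and $H$ is nilpotent. Its image in $\Gamma$ is therefore elementary: it fixes a point of $\mathbb B$, preserves a geodesic, or fixes a cusp. All eigenvalues of the generators are within $\frac1{10}$ of 1.

In the cusp case, the rotation $R$ of a generator preserves a lattice and satisfies $\|R-1\|<1$. Hence $R=1$, which gives (b).

In the geodesic case, no generator exchanges the ends, since it would have eigenvalues $\pm\lambda$. So $H$ is diagonal on the plane spanned by the ends, and unitary on its positive definite complement. In the fixed point case, $H$ preserves a positive definite form on $V$.

It remains to show that two unitary matrices $a,b$ within $\frac1{10}$ of 1 commute if they generate a nilpotent group. Put $b_0=b$ and $b_{i+1}=[a,b_i]$. All $b_i$ are within $\frac1{10}$ of 1, so $\langle b_iy,y\rangle\ne0$ for $y\neq0$. If $a$ commutes with $b_{i+1}$, it commutes with $b_iab_i^{-1}$, hence with $b_i$ by (F). Since $b_i=1$ for large $i$, descending induction finishes the proof. ∎

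In particular, the horoballs $\{|v|_z^2\le\frac1{10}\}$ of distinct cusps are disjoint.

**Lemma 3.** Let $g$ be acute with $\operatorname{dist}(z,gz)\le1$, and let $\gamma$ be $\frac1{100}$-small at $z$. If $g$ and $\gamma$ do not commute, then $g$ fixes a cusp whose vector satisfies $|v|_z^2\le\frac1{400}$.

*Proof.* In an eigenbasis of $g$ we have $\operatorname{Im}\langle gy,y\rangle=\sum\sin(2\pi a_j)|y_j|^2$. Hence
$$\operatorname{Im}\langle gy,y\rangle>0\quad\text{unless } gy=y. \tag{4}$$
The element $\gamma_1=g\gamma g^{-1}$ is $\frac1{10}$-small. Apply Lemma 2 to $\gamma$ and $\gamma_1$.

In case (a), (F) and (4) show that $g$ preserves each eigenspace of $\gamma$ with eigenvalue of modulus 1. If $\gamma$ is loxodromic, $\gamma_1$ has the same axis, so $g$ permutes the two remaining eigenlines. It cannot exchange them, because an acute element has no pair of eigenvalues $\pm\lambda$. Thus $g$ commutes with $\gamma$.

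In case (b), $g$ fixes the cusp. We may choose coordinates so that $g(\zeta,\tau)=(R\zeta,\tau)$. If $\gamma$ has translation vector $b$, then $\gamma_1$ has vector $Rb\ne b$. By (4), $[\gamma_1,\gamma]$ is a nontrivial power of $T$. It is $\frac1{400}$-small by (3), and therefore so is $T$. ∎

## 4. The extension conditions and their cost

Take $\Gamma'$ to be the image of a neat subgroup of $\mathrm{SU}(V)$. Then $L=\mathcal L^{n+1}$, where $\mathcal L$ extends the tautological bundle and has curvature $\omega_0=\omega/(n+1)$. A section $f$ of $mL$ is a homogeneous function of degree $-k$ on the negative vectors, where $k=(n+1)m$. Put
$$s=1/(n+1).$$

Let $F$ be a fixed space of dimension $d$ and codimension $c$. It is the ball of $W^\perp$, for a positive definite subspace $W\subset V$ of dimension $c$. Let $a$ be a positive definite Hermitian operator on $W$, with orthonormal eigenvectors $u_j$ and eigenvalues $a_j$. Expand $f=\sum_I f_Iw^I$ in the coordinates $w_j=\langle\cdot,u_j\rangle$, with $f_I$ a function on the negative vectors of $W^\perp$. Define
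$$\operatorname{ord}_a f=\min\{\textstyle\sum a_jI_j:f_I\ne0\},\qquad x_j(z)=|\langle z,u_j\rangle|^2,\qquad H_a=\sum a_jx_j .$$
Note that $|x|:=\sum x_j$ equals $\sinh^2\operatorname{dist}(z,F)$. If $g$ has fixed space $F$, its nonzero weights define such an operator, and we write $\operatorname{ord}_g$ and $H_g$.

The next statement is a form of the Reid–Tai criterion. Its useful feature is that only acute elements and reflections appear.

**Proposition 4.** A section $f\in H^0(\bar X',mL)$ gives a section of $m\pi^*K_Y$ if both of the following hold.

- (i) At every cusp, $f$ is divisible by $y^{qm}$, where $y=e^{2\pi i\tau/t}$.
- (ii) $\operatorname{ord}_gf\ge m$ for every acute element and every reflection $g\in\Gamma$.

*Proof.* Fix $E$, and put $e=e_E$ and $\nu=\operatorname{ord}_E/e$. By (1), we need $\nu(f)\ge m(1-A_E/e)$.

Let $g\in Q$ generate the inertia group of $E$, acting on its normal direction by $e^{2\pi i/e}$. If a holomorphic function $h$ satisfies $g^*h=e^{2\pi ia}h$ with $0\le a<1$, then $\nu(h)\in a+\mathbb Z_{\ge0}$. Let $p$ be the image under $\mu$ of a general point of $E$.

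*Suppose $p\in X'$.* We may assume $e>1$. Lift $g$ to an element of $\Gamma$ fixing a lift of $p$, and take linear eigencoordinates $w_j$ centered there. Then $\nu(w_j)\ge a_j$. The form $\bigwedge dw_j/w_j$ has at most a simple pole along $E$, so $A_E/e\ge\operatorname{age}g$. It therefore suffices to prove
$$\nu(f)\ge m(1-\operatorname{age}g)\qquad\text{when }\operatorname{age}g<1.$$
If $g$ has a weight $\ge1/2$, it has exactly one, and
$$1-\operatorname{age}(g^2)=2(1-\operatorname{age}g).$$
This doubling cannot continue forever. So some $h=g^{2^l}$ is acute or a reflection, with $1-\operatorname{age}h=2^l(1-\operatorname{age}g)$. The weights of $h$ are at most $2^la_j$. By (ii),
$$\nu(f)\ge2^{-l}\operatorname{ord}_hf\ge2^{-l}m\ge m(1-\operatorname{age}g).$$

*Suppose $p\in D$.* In suitable coordinates with $\zeta(p)=0$, the element $g$ lifts to $(\zeta,\tau)\mapsto(R\zeta,\tau+b)$. As above, $A_E/e\ge\operatorname{age}R$, so we may assume $\operatorname{age}R<1$. By Lemma 1, $g^q$ is a power of $T$, so it fixes $y$. Hence $q\nu(y)$ is a positive integer, and (i) gives $\nu(f)\ge m$. ∎

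Say that a system of linear conditions on the spaces $H^0(mL)$ has *cost* at most $\kappa$ if it has codimension at most $\kappa m^n/n!+o(m^n)$. Put $\Theta=\theta_1(\Gamma)\operatorname{vol}X'$. Since $h^0(mL)\sim\operatorname{vol}(X')\,m^n/n!$, **Theorem A follows once we show that (i) and (ii) cost at most $C\rho^n\Theta$.**

We need a formula for volumes of tubes. In ball coordinates $(z',w)$ with $F=\{w=0\}$, the form $\omega_0^n$ is $n!\,\pi^{-n}(1-|z'|^2-|w|^2)^{-n-1}$ times Lebesgue measure. Also $x_j=|w_j|^2/(1-|z'|^2-|w|^2)$. Changing variables gives, for a $\Gamma'_F$-invariant region $\{x\in\Delta\}$,
$$\operatorname{vol}\bigl(\{x\in\Delta\}/\Gamma'_F\bigr)=(n+1)^n\,\frac{n!}{d!}\Bigl(\int_Z\omega_0^d\Bigr)\int_\Delta(1+|x|)^d\,dx. \tag{5}$$

**Lemma 5.** Let $\mathcal A$ be a finite set of commuting positive definite operators on $W$ that commute with $\Gamma'_F$. The conditions $\operatorname{ord}_af\ge m$ for $a\in\mathcal A$ cost at most
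$$\operatorname{vol}\Bigl(\bigcup_{a\in\mathcal A}\{H_a\le s\}\big/\Gamma'_F\Bigr).$$

*Proof.* The closure $\bar Z$ is smooth, being a component of a fixed locus. The joint eigenspaces of $\mathcal A$ define unitary flat bundles on $Z$. They extend to $\bar Z$, because vertical translations act trivially on $W$.

Group the $f_I$ by their multidegree in these eigenspaces. Each group is a section of $\mathcal L^{k+|I|}\otimes\mathcal E$. Here $\mathcal E$ is unitary flat, and its rank is the number of monomials in the group. This section is holomorphic on $\bar Z$, since near a cusp the $w_j$ are among the coordinates $\zeta_j$.

Choose a very ample $B$ on $\bar Z$ with $B-K_{\bar Z}$ ample. Nakano vanishing and Riemann–Roch give
$$h^0(\mathcal L^l\otimes\mathcal E)\le\operatorname{rk}\mathcal E\cdot\chi(\mathcal L^l\otimes B)=\operatorname{rk}\mathcal E\cdot\Bigl(\frac{l^d}{d!}\int_Z\omega_0^d+O(l^{d-1})\Bigr),$$
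uniformly in $\mathcal E$. Sum this over the groups with $\min_a\sum a_jI_j<m$, and put $I=kx$. The result is a Riemann sum for $m^n/n!$ times (5), with $\Delta=\{\min_a\sum a_jx_j\le s\}$. ∎

## 5. Proof of Theorem A

### 5.1 Cusps

Let $D_i$ be a boundary component. It is an abelian variety on which $L$ is trivial and $-D_i$ is ample. Put $\delta_i=(-D_i|_{D_i})^{n-1}$, and let $T^{l_i}$ generate the vertical translations in $\Gamma'$.

Condition (i) asks for vanishing to order $ql_im$ along $D_i$. For $j>0$ we have $h^0(D_i,-jD_i)=\delta_ij^{n-1}/(n-1)!$. So the condition costs at most $\delta_i(ql_i)^n$.

Put $h=4\pi(\operatorname{Im}\tau-|\zeta|^2)/(l_it)$. Then $e^{-h}$ is a squared norm on the normal bundle of $D_i$, and $\omega_0=-\frac i{2\pi}\partial\bar\partial\log h$. Integration along the fibers gives $\int_{h\ge h_0}\omega_0^n=\delta_i/h_0^n$. By (2), the image in $X'$ of the horoball $\{|v|^2_z\le\frac1{10}\}$ has volume
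$$\delta_i\bigl((n+1)l_i/40\pi\bigr)^n .$$
These horoballs are disjoint and lie in the 1-thin part. Hence (i) costs at most
$$\bigl(40\pi q/(n+1)\bigr)^n\,\Theta. \tag{6}$$

### 5.2 Acute elements with a small weight

Put $s_0=1/20$. Suppose $g$ is acute and $H_g(z)\le s_0$. Write $g-1=\sum(e^{2\pi ia_j}-1)u_ju_j^*$. Then
$$\cosh\operatorname{dist}(z,gz)\le1+2\pi s_0<\cosh1 .$$
Moreover the trace norm of $g-1$ at $z$ is at most $2\pi\sum a_j(1+2x_j)<7$.

The operators of trace norm at most 7 can be covered by $C_1^n$ sets of diameter at most $1/300$ in operator norm, with $C_1$ absolute. Indeed, discarding singular values below $\epsilon$ leaves an operator of rank at most $7/\epsilon$. Such an operator is a product of two bounded matrices with $O(n/\epsilon)$ entries, and the usual volume bound for nets applies.

Fix an integer $r>\max(q,320C_1^2)$. Let $\mathcal J$ be the set of acute elements having a weight in $(0,1/r]$. By Lemma 1, no element of $\mathcal J$ fixes a cusp. If $g,g'\in\mathcal J$ satisfy $H_g(z)\le s_0$ and $\|g-g'\|_z\le1/300$, then $g^{-1}g'$ is $\frac1{100}$-small. So $g$ and $g'$ commute, by Lemma 3. This proves:

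**(∗)** For every $z$, the set $\{g\in\mathcal J:H_g(z)\le s_0\}$ is a union of at most $C_1^n$ commuting families.

Fix $F$. Applying (∗) at a point of $F$, divide the elements of $\mathcal J$ with fixed space $F$ into at most $C_1^n$ commuting families. Consider one family. In a common eigenbasis, let $\Delta\subset\mathbb R^c_{\ge0}$ be the union of its simplices $\{\sum a_jx_j\le1\}$. Put
$$J(\sigma)=\int_{\sigma\Delta}(1+|x|)^ddx=\sigma^c\int_\Delta(1+\sigma|x|)^ddx .$$
Let $\Delta_j$ be the union of those simplices with $a_j\le1/r$. The sets $\Delta_j$ cover $\Delta$. If $\mathbf e_j$ is the $j$-th coordinate vector, the map $x\mapsto(x+r\mathbf e_j)/2$ sends $\Delta_j$ into $\Delta$. Therefore
$$J(s_0)\ge(s_0/2)^n\int_{\Delta_j}(r+|x|)^ddx .$$
Put $\beta=\max(s,1/r)$. Since $1+s|x|\le\beta(r+|x|)$, summing over $j$ gives
$$J(s)\le n(40\beta)^nJ(s_0).$$

Let $U_F$ be the union of the sets $\{H_g\le s_0\}$, over all $g\in\mathcal J$ with fixed space $F$. By Lemma 5 and (5), the conditions (ii) for these $g$ cost at most
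$$C_1^n\,n(40\beta)^n\operatorname{vol}(U_F/\Gamma'_F).$$

A commuting family has a common eigenbasis, so its members have at most $2^{n+1}$ different fixed spaces. By (∗), each point lies in at most $2^{n+1}C_1^n$ of the sets $U_F$. All these sets lie in the 1-thin part. Summing over $F$ modulo $\Gamma'$, the total cost for $\mathcal J$ is at most
$$2n(80C_1^2\beta)^n\,\Theta. \tag{7}$$
For $n\ge r$ this is at most $2n4^{-n}\Theta$.

### 5.3 The remaining elements

The remaining elements in (ii) are the reflections and the acute elements whose nonzero weights all exceed $1/r$. Let $\mathcal F$ be the set of their fixed spaces. These have codimension at most $r$. For each $F\in\mathcal F$ choose one such element $g_F$, equivariantly under $\Gamma'$.

Let $T_F(\sigma)=\{|x|\le\sigma\}$. By Lemma 5 with the scalar operator $a=1/r$, the remaining conditions along $F$ cost at most $\operatorname{vol}(T_F(rs)/\Gamma'_F)$.

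There is no uniform pointwise bound on the overlap of these tubes, because of cusps and large dihedral groups. We first remove the points responsible for this. Call $p\in F$ *bad* if some element that is $\frac1{100}$-small at $p$ fails to commute with $g_F$.

**Lemma 6.** The bad points occupy at most a quarter of the volume of $F/\Gamma'_F$.

*Proof.* We construct a number $\epsilon>0$ and a $\Gamma'_F$-invariant family of nonzero vectors $v\in W^\perp$, taken up to unit scalars, with two properties:

- the sets $\{p\in F:|v|_p\le\epsilon\}$ are pairwise disjoint;
- the sets $\{p\in F:|v|_p\le\epsilon/2\}$ cover the bad points.

If $g_F$ is acute, take the vectors of the cusps fixed by $g_F$, with $\epsilon^2=\frac1{10}$. Lemmas 2 and 3 give both properties. If $F$ is a point, this family is empty and we are done.

Now let $g=g_F=1-2uu^*$ be a reflection. Consider the nonzero projections $v$ to $u^\perp$ of vectors in $\tilde\Gamma u$. By discreteness, every complex line containing such a projection contains a shortest one. Take these shortest vectors, with $\epsilon=\frac1{50}$.

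If $\gamma$ shows that $p$ is bad, the projection of $\gamma u$ is nonzero and has norm at most $\frac1{100}$ at $p$. This gives the second property.

For the first, suppose $|v|_p\le\frac1{50}$. After multiplying by a unit scalar, $u'=\lambda u+v$ lies in $\tilde\Gamma u$, where $\lambda=(1-\langle v,v\rangle)^{1/2}$. Let $g'$ be the reflection in $u'$. Expanding $u'u'^*-uu^*$ shows that $b=g'g$ is $\frac1{10}$-small at $p$. Also
$$b-b^{-1}=4\lambda\,\xi_v,\qquad \xi_v=vu^*-uv^* .$$
Suppose also $|v'|_p\le\frac1{50}$. By Lemma 2, $\xi_v\xi_{v'}-\xi_{v'}\xi_v$ has rank at most one: it vanishes in case (a), and its image lies in the cusp line in case (b). Its restriction to $u^\perp$ is $v'v^*-vv'^*$. So $v$ and $v'$ are proportional, which proves the first property.

Finally fix $v$, and work on $F$ modulo the stabilizer of $v$ up to scalars. The function $x=|\langle v,p\rangle|^2$ has volume density proportional to
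$$(x+\langle v,v\rangle)^{d-1}\qquad\text{on } x\ge\max(0,-\langle v,v\rangle).$$
This is the volume formula for tubes about a hyperplane, for horoballs, or for balls, according as $v$ is positive, isotropic or negative. Hence $|v|_p^2$ has nondecreasing density on $[0,\infty)$. So $\{|v|_p\le\epsilon/2\}$ has at most a quarter of the volume of $\{|v|_p\le\epsilon\}$. Sum over the family modulo $\Gamma'_F$. ∎

Choose an integer $M\ge2$ that bounds the size of a $\frac1{600}$-separated subset of the ball of radius 4, in any complex normed space of dimension at most $4r^2$. Put $\sigma_0=\sinh^2(1/(2M))$. Let $T_F^{\rm good}$ be the part of $T_F(\sigma_0)$ whose orthogonal projection to $F$ is not bad.

**Lemma 7.** Each $z\in\mathbb B$ lies in at most $n^{C_2}$ of the sets $T_F^{\rm good}$, with $C_2$ absolute.

*Proof.* Suppose $z\in T_F^{\rm good}\cap T_{F'}^{\rm good}$, and let $H=\langle g_F,g_{F'}\rangle$. An element of $H$ that is $\frac1{200}$-small at $z$ is $\frac1{100}$-small at both projections of $z$. It is therefore central in $H$.

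A word $h$ of length at most $M$ moves $z$ by at most 1, so $\|h^{\pm1}\|_z<3$. The operator $h-1$ has image in $W+W'$ and kills $(W+W')^\perp$. It thus lies in a fixed space of dimension at most $4r^2$. Two such words within $\frac1{600}$ of each other agree modulo the center $Z(H)$. So the word ball of radius $M$ in $H/Z(H)$ has at most $M$ elements. This forces
$$|H/Z(H)|\le M .$$
By Schur's theorem, $[H,H]$ is finite. The generators have finite order, so $H$ is finite.

Let $P_F$ be the orthogonal projection onto $W$. We claim that $\operatorname{tr}(P_FP_{F'})$ lies in a finite set $\Sigma$ depending only on $r$ and $M$. The nontrivial irreducible constituents of $V$ under $H$ have total dimension at most $2r$. On each, $H$ acts through a projective group of order at most $M$. Up to conjugacy and scalars, this leaves finitely many possibilities for the pair $(g_F,g_{F'})$ on the constituent. Since $P_F$ and $P_{F'}$ are sums of their spectral projections, the claim follows.

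Now restrict to one codimension $c$. Both projections are orthogonal for an $H$-invariant positive definite form. So $\operatorname{tr}(P_FP_{F'})=c$ only when $F=F'$. We use the polynomial method for sets with few angles (cf. [DGS]). The polynomial
$$P\longmapsto\prod_{t\in\Sigma\setminus\{c\}}\bigl(\operatorname{tr}(P_FP)-t\bigr)$$
on $\operatorname{End}V$ is nonzero at $P_F$ and vanishes at the other $P_{F'}$. These polynomials are thus linearly independent, and there are at most $((n+1)^2+1)^{|\Sigma|}$ of them. Sum over $c\le r$. ∎

The tubes $T_F(\sigma_0)$ lie in the 1-thin part. Lemmas 6 and 7 give
$$\sum_{F\in\mathcal F/\Gamma'}\operatorname{vol}(T_F(\sigma_0)/\Gamma'_F)\le\tfrac43n^{C_2}\Theta .$$
On $|x|\le rs$ we have $(1+|x|)^d\le e^r$. At least half of the simplex $|x|\le\sigma_0$ has $|x|\ge\sigma_0/2$. So by (5),
$$\frac{\operatorname{vol}(T_F(rs)/\Gamma'_F)}{\operatorname{vol}(T_F(\sigma_0)/\Gamma'_F)}\le\frac{2e^r(rs/\sigma_0)^c}{(1+\sigma_0/2)^{n-c}} .$$
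Since $c\le r$, the remaining conditions cost at most
$$C_3\,n^{C_2}(1+\sigma_0/2)^{-n}\,\Theta. \tag{8}$$

The sum of (6), (7) and (8) is at most $C\rho^n\Theta$, with $C$ and $\rho<1$ absolute. This proves Theorem A. ∎

## 6. Proof of Theorem B

Now $\mathcal D$ is arbitrary and $\Gamma$ is irreducible and arithmetic. **Constants may depend on $\mathcal D$, but not on $\Gamma$.** Put $b=[G:G^\circ]$, and let $\kappa$ be the degree of the trace field of $\Gamma^\circ$. We use two known results.

**(BS1)** For irreducible arithmetic lattices $\Gamma_i^\circ\subset G^\circ$, one has $\theta_R(\Gamma_i^\circ)\to0$ for every $R$ in each of these cases:

- they are pairwise incommensurable up to conjugacy, or are pairwise nonconjugate congruence lattices [FHR, Theorem A and the remark after it];
- they are pairwise nonconjugate and $G^\circ$ is simple of rank at least 2 [ABB, Theorem 1.5].

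**(BS2)** There is $c>0$ such that $\theta_{c\kappa}(\Gamma^\circ)\le e^{-c\kappa}$ [FHR, Theorem D].

A lattice has finite index in its normalizer, so $\Gamma^\circ$ determines $\Gamma$ up to finitely many choices. By (BS1), it suffices to prove the following.

**Theorem B′.** If $\theta_R(\Gamma_i^\circ)\to0$ for all $R$, then $\mathcal D/\Gamma_i$ is of general type for all large $i$.

Define
$$B_\infty=\sum_{\mu(E)\subset D}e_EE,\qquad B_0=\sum_{\mu(E)\not\subset D,\ e_E>1}e_EE .$$
By (1),
$$3\pi^*K_Y\ \ge\ \mu^*L+(\mu^*L-3B_\infty)+(\mu^*L-3B_0). \tag{9}$$
The first term is big. We show that the other two are pseudoeffective for large $i$.

### 6.1 The boundary

**Proposition 8.** There is $\theta_0>0$ such that $\mu^*L-3B_\infty$ is pseudoeffective whenever $\theta_1(\Gamma^\circ)<\theta_0$.

*Proof.* We may assume $X$ is noncompact. We construct a singular metric on $L$ that agrees with the invariant metric outside the thin part.

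*Step 1: positive nilpotent elements.* The complexified group acts on the compact dual of $\mathcal D$. Put
$$\mathcal C=\{\xi\in\mathfrak g:\exp(it\xi)\mathcal D\subset\mathcal D\text{ for all }t\ge0\}.$$
This is a closed convex $\operatorname{Ad}G$-invariant cone. It contains no line, by Liouville's theorem. By the Siegel domain description of $\mathcal D$, it contains the cones used in the toroidal construction.

Let $\mathcal P$ be the set of nonzero nilpotent $\xi\in\mathcal C$ with $e^\xi\in\Gamma$. Let $\|\cdot\|_w$ be the Cartan norm on $\mathfrak g$ at $w\in\mathcal D$. On the nilpotent cone, the function $\xi\mapsto\operatorname{dist}(w,e^\xi w)$ is proper and vanishes only at 0. Near 0 it is comparable to $\|\xi\|_w$, because the two Cartan components of a nilpotent element have equal norm.

For small $\epsilon$, put
$$S(x)=\{\xi\in\mathcal P:\|\xi\|_x\le\epsilon\}.$$
This set is finite, and it is empty outside the 1-thin part of $\Gamma^\circ$. By the Zassenhaus lemma it generates a nilpotent Lie algebra.

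This algebra is abelian. Otherwise, take a noncentral element $\eta$ of its second center. For $\xi\in S(x)$, the whole line $\operatorname{Ad}(e^{t\eta})\xi=\xi+t[\eta,\xi]$ lies in $\mathcal C$. So $[\eta,\xi]=0$ for all generators $\xi$, a contradiction.

*Step 2: local plurisubharmonic functions.* For a finite commuting set $S\subset\mathcal P$, define
$$\Phi_S(w)=\sup\Bigl\{\sum_{\xi\in S} t_\xi:\ t_\xi\ge0,\ \exp\bigl(-i\textstyle\sum t_\xi\xi\bigr)w\in\mathcal D\Bigr\},$$
with $\Phi_\emptyset=0$. Decreasing some of the $t_\xi$ preserves the constraint.

Suppose $w=\exp(i\eta)z$, where $\eta=\sum t_\xi\xi$ and $z\in\mathcal D$. The Schwarz lemma for $\tau\mapsto\exp(\tau\eta)z$ on the upper half-plane $\mathbb H$ bounds $\operatorname{dist}(w,e^\eta w)$. As $\eta$ is nilpotent, this bounds $\|\eta\|_w$. Since $\mathcal C$ is closed and contains no line,
$$\sum t_\xi\|\xi\|_w\le C. \tag{10}$$
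In the other direction, homogeneity gives $\Phi_S(w)\ge c/\|\xi\|_w$ for each $\xi\in S$.

The open set
$$\{(w,\tau)\in\mathcal D\times\mathbb H^S:\exp(-\textstyle\sum\tau_\xi\xi)w\in\mathcal D\}$$
is isomorphic to $\mathcal D\times\mathbb H^S$, so it is pseudoconvex. Its fibers over $w$ are connected tubes. Kiselman's minimum principle [Ki] says that on such a set, the fiberwise infimum of a plurisubharmonic function independent of $\operatorname{Re}\tau$ is plurisubharmonic. Applied to $-\sum\operatorname{Im}\tau_\xi$, it shows that $-\Phi_S$ is plurisubharmonic.

*Step 3: gluing.* There is $\epsilon'>0$ such that $S(x)$ contains
$$S_0(w)=\{\xi\in\mathcal P:\|\xi\|_w\le\epsilon'\}$$
whenever $\operatorname{dist}(x,w)\le2$. For such $x$, (10) gives
$$\Phi_{S_0(w)}(w)\le\Phi_{S(x)}(w)\le\Phi_{S_0(w)}(w)+C/\epsilon' .$$
Choose $A>C/\epsilon'$ and set
$$\phi(w)=\sup_{\operatorname{dist}(x,w)\le2}\bigl(-\Phi_{S(x)}(w)-A\operatorname{dist}(x,w)^2\bigr).$$
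Terms with $\operatorname{dist}(x,w)>1$ are smaller than the term $x=w$. So locally the supremum may be taken over a fixed bounded set of points $x$, and only finitely many sets $S(x)$ occur. The Hessian of $\operatorname{dist}(x,\cdot)^2$ is bounded on the ball of radius 2. Hence, with $dd^c=\frac i{2\pi}\partial\bar\partial$, the function $\phi\le0$ is $\Gamma$-invariant, upper semicontinuous, and satisfies:

- $dd^c\phi\ge-A'\omega$ for a constant $A'$;
- $\phi=0$ outside the 1-thin part of $\Gamma^\circ$;
- $\phi(w)\le-c/\|\xi\|_w$ for $\xi\in S_0(w)$.

*Step 4: the singularity along $B_\infty$.* Let $\mu(E)\subset D$ and $e=e_E$. Take a disc in $Y$ transverse to $\pi(E)$ at a general point. Its preimage near $E$ has coordinate $u=e^{2\pi i\tau/e}$. The punctured disc lifts to a holomorphic map $w:\mathbb H\to\mathcal D$ with $w(\tau+1)=gw(\tau)$ for some $g\in\Gamma$.

By the toroidal construction, $g^e$ is the exponential of a nonzero nilpotent element of $\mathcal C$. Since $X$ is noncompact, $\operatorname{Ad}\Gamma^\circ$ preserves a lattice in $\mathfrak g$. So the eigenvalues of $\operatorname{Ad}g^b$ are roots of unity of bounded degree. Thus $g^{q'}=e^\xi$, with $\xi\in\mathcal P$ and $q'$ depending only on $\mathcal D$.

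The Schwarz lemma now gives $\|\xi\|_{w(\tau)}\le C/\operatorname{Im}\tau$ for large $\operatorname{Im}\tau$. Therefore, near a general point of $E$,
$$\phi\le c_1e_E\log|u|^2, \tag{11}$$
with $c_1>0$ depending only on $\mathcal D$.

*Step 5: increasing the singularity.* We use the following result of Darvas, Di Nezza and Lu [DDL, Lemma 4.3]. Let $\psi_1\le\psi$ be plurisubharmonic weights on a big line bundle, with non-pluripolar masses $0<m_1\le m_0$. If $\lambda>1$ and $\lambda^n(m_0-m_1)<m_0$, then some plurisubharmonic weight is at most $\lambda\psi_1+(1-\lambda)\psi$.

Let $\psi$ be the weight of the invariant metric on $L$, and let $\psi_1=\psi+\phi/A'$. Both are locally bounded above near $D$, by the Schwarz lemma, so both extend plurisubharmonically. Their masses satisfy
$$m_0=\operatorname{vol}X',\qquad m_1\ge(1-\theta_1(\Gamma^\circ))\,m_0 .$$
Take $\lambda=\max(2,3A'/c_1)$ and $\theta_0=\lambda^{-n}$. We obtain a plurisubharmonic weight at most $\psi+\lambda\phi/A'$. By (11) and Siu's decomposition, the pullback of its curvature current dominates $3B_\infty$. ∎

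### 6.2 Fixed loci

For $Z=F/\Gamma'_F$, let $q_Z$ be the order of the pointwise stabilizer of $F$ in $\Gamma$. Put $\operatorname{vol}Z=\int_Z\omega^{\dim Z}$.

**Lemma 9.** There is $C$ such that $\mu^*L-3B_0$ is big whenever $C\sum_Zq_Z^n\operatorname{vol}Z<\operatorname{vol}X'$.

*Proof.* Each component $E$ of $B_0$ maps into the closure of some $Z$ with $q_Z\ge e_E$. So it suffices to impose vanishing to order $3q_Zm$ along every $Z$. We impose it on cusp forms, that is, on sections of $mL-D$. They are bounded in the invariant metric, and they form a space of dimension $\sim\operatorname{vol}(X')\,m^n/n!$.

Let $Z$ be a component of the fixed locus of $g$. Let $\tilde Z$ be a normal crossing compactification of $Z$ mapping to $\bar X'$. On the pullback of $\Omega^1(\log D)$ to $\tilde Z$, let $\mathcal N$ be the sum of the eigenbundles of $g$ with eigenvalue different from 1. This is an orthogonal direct summand, and it extends the conormal bundle of $Z$. Its metric is good and Griffiths semipositive, so $\mathcal N$ is nef.

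If a cusp form vanishes to order $j$ along $Z$, its leading term is a section of $L^m\otimes\operatorname{Sym}^j\mathcal N$. This section is bounded, by Cauchy's estimate on $\mathcal D$, so it extends to $\tilde Z$. For an integer $\lambda\ge1$, vanishing to order $\lambda m$ therefore imposes at most
$$h^0\bigl(\tilde Z,L^m\otimes\operatorname{Sym}^{\lambda m}(\mathcal O\oplus\mathcal N)\bigr)=(L+\lambda h)^n\,m^n/n!+o(m^n)$$
conditions. Here $h$ is the nef tautological class on the $n$-fold $\mathbb P(\mathcal O\oplus\mathcal N)$.

Chern numbers of bundles with good metrics are integrals of their Chern forms [Mu, Theorem 1.4]. Here these forms are bounded in terms of the curvature of $\mathcal D$. So $(L+\lambda h)^n\le C\lambda^n\operatorname{vol}Z$. Take $\lambda=3q_Z$ and sum over $Z$. ∎

Put $N_R(p)=\#\{\gamma\in\Gamma:\operatorname{dist}(p,\gamma p)\le R\}$.

**Lemma 10.** There is $C$ such that $N_1\le C\kappa^C$ on at least half of the volume of every $Z$.

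*Proof.* Each $\gamma\in\Gamma^\circ$ acts on the Lie algebra of the defining $\mathbb Q$-group. Its characteristic polynomial there is integral, of degree at most $\kappa\dim G$. The eigenvalues not occurring on $\mathfrak g$ have modulus 1.

Suppose a conjugate of $\gamma$ is within $c\kappa^{-2}$ of the identity, with $c$ small. The logarithmic Mahler measure of this polynomial is then $O(c\kappa^{-2})$. Dobrowolski [Do] bounds it below by a constant times $(\log 3\kappa)^{-3}$, unless all roots are roots of unity. So they are roots of unity, of order $O(\kappa^2)$. Those occurring on $\mathfrak g$ must then equal 1, and $\gamma$ is unipotent.

If $X$ is compact, it follows that $\gamma=1$. A packing argument then gives $N_1\le C\kappa^{2\dim G}$ everywhere.

If $X$ is noncompact, $\kappa$ is bounded. So all elements of conjugates of $\Gamma$ in a fixed neighborhood of 1 are unipotent. Also, torsion elements have bounded order, so they lie in finitely many conjugacy classes of $G$. We now use a limiting argument of the kind in [Ge].

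Suppose the lemma fails. After conjugating, we find lattices $\Gamma_i$ containing one element $g$ with fixed space $F$, such that $N_1>i$ on at least half of $Z_i$. The centralizer $H$ of $g$ acts properly and transitively on $F$, and $\Gamma'_{i,F}$ is a lattice in $H$. Push the invariant probability measure of $\Gamma'_{i,F}\backslash H$ forward by $h\mapsto h^{-1}\Gamma_ih$. Let $\nu$ be a weak limit of these measures on the compact space of closed subgroups of $G$. Then $\nu$ is $H$-invariant. Every subgroup in its support contains $g$ and has a Lie algebra consisting of nilpotent elements.

Fix $\delta>0$. The subgroups containing some $e^\xi$, with $\xi$ nilpotent and $\delta/2\le\|\xi\|\le\delta$, form a closed set. For large $i$ this set has measure at least $1/2$. Indeed, $N_1>i$ produces a nontrivial element very close to 1, and we take a power of it. So the set has $\nu$-measure at least $1/2$. Letting $\delta\to0$, the nondiscrete subgroups have $\nu$-measure at least $1/2$.

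Let $H^+\subset H$ be generated by the unipotent one-parameter subgroups. By Poincaré recurrence, an $H^+$-invariant probability measure on a Grassmannian of $\mathfrak g$ is supported on fixed points. Hence $g$ and $H^+$ normalize a nonzero subalgebra consisting of nilpotent elements. By the Borel–Tits theorem they normalize a proper parabolic subgroup. So they fix a point of the visual boundary of $\mathcal D$.

The geodesic ray from a point of $F$ to this boundary point is fixed by $g$, so it lies in $F$. But $F$ is a point or a Hermitian symmetric space of noncompact type, and $H^+$ acts on it as the identity component of its isometry group. This group fixes no point at infinity, a contradiction. ∎

*Proof of Theorem B′.* Let $R\ge1$, and let $\Omega\subset X'$ be measurable, with $R/4$-neighborhood $\Omega^+$. Consider the normal tubes of radius $R/4$ over the sets $Z\cap\Omega$. By nonpositive curvature, each has volume at least $cR^2\operatorname{vol}(Z\cap\Omega)$, counted with multiplicity.

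Suppose a point of $\mathcal D$ lies within $R/4$ of both $p$ and a fixed space $F'$. Then an element defining $F'$ moves $p$ by at most $R$. This bounds the multiplicity of the tubes, and gives
$$cR^2\sum_Z\operatorname{vol}(Z\cap\Omega)\le\bigl(\sup_\Omega N_R\bigr)\operatorname{vol}\Omega^+. \tag{12}$$

Put $M=C\kappa^C$, as in Lemma 10. Then $q_Z\le M$ for all $Z$. Let $\Omega_1$ be the complement of the $2R$-thin part of $\Gamma^\circ$. On $\Omega_1$ we have $N_R\le b$, so every $Z$ meeting it has $q_Z\le b$. Let $\Omega_2=\{N_1\le M\}\setminus\Omega_1$.

By Lemma 10, $\Omega_1\cup\Omega_2$ contains at least half of each $Z$. Apply (12) to $\Omega_1$ with parameter $R$, and to $\Omega_2$ with parameter 1. This gives
$$\frac{\sum_Zq_Z^n\operatorname{vol}Z}{\operatorname{vol}X'}\ \le\ C\Bigl(R^{-2}+M^{n+1}\theta_{2R+1}(\Gamma^\circ)\Bigr).$$

For fixed $R$, the last term tends to 0 along our sequence. On subsequences with $\kappa$ bounded, this is the hypothesis. On subsequences with $\kappa\to\infty$, it follows from (BS2). Since $R$ is arbitrary, the left side tends to 0.

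So Lemma 9 and Proposition 8 both apply for large $i$, and (9) shows that $K_Y$ is big. ∎

This proves Theorem B. Corollary C follows by applying Theorem A for $n\ge N$ and Theorem B for each $n<N$.

## References

- [ABB] M. Abért, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov, J. Raimbault, I. Samet, *On the growth of $L^2$-invariants for sequences of lattices in Lie groups*, Ann. of Math. 185 (2017).
- [AMRT] A. Ash, D. Mumford, M. Rapoport, Y.-S. Tai, *Smooth compactifications of locally symmetric varieties*, 2nd ed., Cambridge, 2010.
- [BT] B. Bakker, J. Tsimerman, *The Kodaira dimension of complex hyperbolic manifolds with cusps*, Compos. Math. 154 (2018).
- [Bo] L. Borisov, *A finiteness theorem for subgroups of* Sp(4,ℤ), J. Math. Sci. 94 (1999).
- [DDL] T. Darvas, E. Di Nezza, C. H. Lu, *The metric geometry of singularity types*, J. Reine Angew. Math. 771 (2021).
- [DGS] P. Delsarte, J.-M. Goethals, J. J. Seidel, *Bounds for systems of lines, and Jacobi polynomials*, Philips Res. Rep. 30 (1975).
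- [Do] E. Dobrowolski, *On a question of Lehmer and the number of irreducible factors of a polynomial*, Acta Arith. 34 (1979).
- [FHR] M. Frączyk, S. Hurtado, J. Raimbault, *Benjamini–Schramm convergence of arithmetic locally symmetric spaces*, arXiv:2602.01784.
- [Ge] T. Gelander, *Kazhdan–Margulis theorem for invariant random subgroups*, Adv. Math. 327 (2018).
- [GHS] V. Gritsenko, K. Hulek, G. K. Sankaran, *The Kodaira dimension of the moduli of K3 surfaces*, Invent. Math. 169 (2007).
- [HM1] S. Horinaga, Y. Maeda, *On the singularities and the Kodaira dimension of unitary Shimura varieties*, arXiv:2609.18146.
- [HM2] S. Horinaga, Y. Maeda, *The Kodaira dimension of modular varieties of tube type*, arXiv:2611.41633.
- [HMY] S. Horinaga, Y. Maeda, T. Yamauchi, *The Kodaira dimension of even-dimensional ball quotients*, arXiv:2507.22203.
- [Ki] C. O. Kiselman, *The partial Legendre transformation for plurisubharmonic functions*, Invent. Math. 49 (1978).
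- [Ko] S. Kondō, *Moduli of plane quartics, Göpel invariants and Borcherds products*, arXiv preprint, June 2009.
- [Ma] S. Ma, *On the Kodaira dimension of orthogonal modular varieties*, Invent. Math. 212 (2018).
- [Mo] N. Mok, *Projective algebraicity of minimal compactifications of complex-hyperbolic space forms of finite volume*, Progr. Math. 296 (2012).
- [Mu] D. Mumford, *Hirzebruch's proportionality theorem in the non-compact case*, Invent. Math. 42 (1977).
- [Ta] Y.-S. Tai, *On the Kodaira dimension of the moduli space of abelian varieties*, Invent. Math. 68 (1982).
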